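\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}

\title{Monopoles, rational maps and flat connections\\ on $3$-manifolds with a conical end}
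\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed $3$-manifold $Y$ minus a point, with any metric having a conical end. When the flat $SU(2)$ connections on $Y$ are nondegenerate, we classify all monopoles of small mass on $X$. The moduli space has one component for each flat connection, and this component is the quotient of the space of rational maps by a $3$-dimensional subgroup of $SL(2,\C)$. If the end is Euclidean, one bound on the mass serves for all charges. In particular, the analogue of the Atiyah--Jones conjecture is false on these manifolds, and we find the statement that replaces it.
\\
For arbitrary mass, and any rational homology sphere $Y$, we prove that every rational map comes from a monopole, and that the signed count of these monopoles is $|H_1(Y,\mathbb{Z})|$.
\end{abstract}

Let $Y$ be a closed, connected, oriented $3$-manifold and $X$ the complement of a point in $Y$. We equip $X$ with a metric $g$ having a conical end. This means that the complement of a relatively compact open set is
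$$X_\infty=[1,\infty)\times\Sigma,\qquad g=dr^2+r^2g_\Sigma,$$
where $(\Sigma,g_\Sigma)$ is a $2$-sphere with any metric. Starting the cone at $r=1$ is only a choice of scale, and nothing is assumed about $g$ elsewhere. We identify $\Sigma$ conformally with $\mathbb{CP}^1$, and write $\lambda_1(\Sigma)$ for the first nonzero eigenvalue of its Laplacian. A Euclidean end has $\lambda_1(\Sigma)=2$.

Let $E\to X$ be the rank $2$ bundle with structure group $SU(2)$, and give $\mathfrak{su}(2)$ the norm $|\Phi|^2=-\frac12\tr\,\Phi^2$. By a solution we mean a smooth connection $A$ and a section $\Phi$ of $\mathfrak{su}(E)$ satisfying the Bogomolny equation
\begin{equation}\label{eq:Bog}
\ast F_A=\nabla_A\Phi .
\end{equation}
A solution on $X$ is a monopole of mass $m>0$ if $|\Phi|\to m$ uniformly at infinity. Every solution with finite energy and $\Phi\neq0$ is of this kind \cite{Fadel23}. The charge $k$ is the degree of the positive eigenbundle of $i\Phi$ over a large sphere.

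\begin{definition}
The moduli space $\cM_{k,m}$ is the set of monopoles of charge $k$ and mass $m$ modulo all gauge transformations, with the topology of smooth convergence on compact sets. Fix $x_0=(1,z_0)\in X_\infty$. The framed moduli space $\tM_{k,m}$ is defined in the same way, using monopoles together with an $SU(2)$-frame of $E_{x_0}$. Thus $\cM_{k,m}=\tM_{k,m}/SU(2)$.
\end{definition}

Let $\Rat_k$ be the space of all holomorphic maps $\mathbb{CP}^1\to\mathbb{CP}^1$ of degree $k$, with $SL(2,\C)$ acting on the target. Monopoles on Euclidean $\R^3$ were classified in terms of rational maps by Donaldson \cite{Don84}. In the version due to Jarvis \cite{Jarvis}, the result reads $\cM_{k,m}\cong\Rat_k/SU(2)$. We shall see that on $X$ the answer also involves the fundamental group, through
$$\cR(Y)=\mathrm{Hom}(\pi_1(Y),SU(2)).$$
Call $\rho\in\cR(Y)$ nondegenerate if $H^1(Y,\mathrm{ad}\,\rho)=0$, and define a subgroup of $SL(2,\C)$ by
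$$G_\rho=\begin{cases} SU(2) & \text{if $\rho$ is central,}\\ SU(1,1) & \text{if $\rho$ is abelian but not central,}\\ \{\text{upper triangular matrices with real diagonal}\} & \text{if $\rho$ is irreducible.}\end{cases}$$
Our main result is the following classification.

\begin{theorem}\label{Main}
Let $\rho\in\cR(Y)$ be nondegenerate and $k\geq1$. There is $\mu>0$ such that, for $0<m<\mu$, the monopoles which are close to the flat connection $\rho$ on a fixed compact core of $X$ form a connected component of $\cM_{k,m}$, homeomorphic to $\Rat_k/G_\rho$.

If every $\rho\in\cR(Y)$ is nondegenerate, then for $0<m<\mu$ there are a homeomorphism and a homotopy equivalence
\begin{equation}\label{eq:Class}
\cM_{k,m}\ \cong\bigsqcup_{[\rho]\in\cR(Y)/SU(2)}\Rat_k/G_\rho,\qquad\qquad \tM_{k,m}\ \simeq\ \cR(Y)\times\Rat_k .
\end{equation}

If $\lambda_1(\Sigma)\geq2$, and in particular if the end is Euclidean, then $\mu$ can be chosen independently of $k$ in both statements.
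\end{theorem}

The rational map is obtained by scattering along the rays of the cone. A connection makes $E|_{\{1\}\times\Sigma}$ into a holomorphic bundle $\sE$, and the decaying solutions of $(\nabla_r-i\Phi)e=0$ form a holomorphic line subbundle of degree $-k$. Let $\tM^\circ_{k,m}\subset\tM_{k,m}$ be the open set where $\sE$ is trivial. For small mass it is the whole space. On this set the framing at $x_0$ extends uniquely to a holomorphic frame, so the subbundle defines a map
$$\rat:\tM^\circ_{k,m}\to\Rat_k .$$
Our second result needs neither small mass nor nondegeneracy.

\begin{theorem}\label{Main2}
For every $m>0$ and $k\geq1$, the map $\rat$ is continuous and proper. If $b^1(Y)=0$, or equivalently $b^2(X)=0$, it is surjective. More precisely, the monopoles with a given rational map are the zeros of an oriented Fredholm map of index $0$ and degree $\pm|H_1(Y,\mathbb{Z})|$.
\end{theorem}

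All representations are nondegenerate if $\pi_1(Y)$ is finite. The same holds for the Brieskorn homology spheres $\Sigma(p,q,r)$, which have exactly $2|\lambda(Y)|$ irreducible classes, where $\lambda$ is Casson's invariant \cite{FS}. Segal \cite{Segal} proved that the inclusion of $\Rat_k$ in the space $\mathrm{Map}_k(S^2,S^2)$ of continuous maps is a homotopy equivalence up to dimension $k$. Together with $\Rat_1=PSL(2,\C)$, these facts give

\begin{corollary}\label{cor:Main}
Suppose the end is Euclidean, every $\rho\in\cR(Y)$ is nondegenerate, and $0<m<\mu$.
\begin{enumerate}
\item For every $k\geq1$ there is a map $\tM_{k,m}\to\cR(Y)\times\mathrm{Map}_k(S^2,S^2)$ which is a homotopy equivalence up to dimension $k$.
\item $\cM_{1,m}$ consists of one $\R^3$ for each central class, one $S^2\times\R$ for each other abelian class, and one $\mathbb{RP}^3$ for each irreducible class. For the Poincar\'e sphere it is $\R^3\sqcup\mathbb{RP}^3\sqcup\mathbb{RP}^3$.
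\item If $Y=\Sigma(p,q,r)$, then $\cM_{k,m}$ has exactly $1+2|\lambda(Y)|$ components for every $k\geq1$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item On $\R^3$ the moduli space approximates the space of all configurations, in a range of dimensions that grows with $k$ \cite{Taubes}. This is the monopole version of the conjecture of Atiyah and Jones \cite{AJ}. The configurations of a given charge form a connected space, so by corollary \ref{cor:Main} the analogous statement on $X$, at fixed mass, can fail already for $\pi_0$.
\item We do not treat links of higher genus, or metrics which are only asymptotic to a cone. Nor do we classify the monopoles near a degenerate flat connection.
\end{enumerate}
\end{remark}

The paper is organized as follows. Section \ref{sec:Prelim} collects the standard tools and defines the rational map. Section \ref{sec:Cone} solves a Dirichlet problem on the end, with prescribed rational map and with estimates independent of the charge. In section \ref{sec:Proof} these solutions are matched with solutions on the compact part. For small mass the matching has an obstruction of dimension at most $3$: to leading order, the Higgs field must commute with the image of $\rho$. Theorem \ref{Main} follows once we know that the obstruction has essentially one zero on each $G_\rho$-orbit in $\Rat_k$, and the inequality behind this is proved in section \ref{sec:Unique}. Section \ref{sec:Degree} proves theorem \ref{Main2}.

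The idea of studying $3$-manifolds through their monopole moduli spaces goes back to Braam \cite{Braam}, for hyperbolic ends, and to Floer \cite{Floer87,Floer95} and Ernst \cite{Ernst}, for Euclidean ends. Floer's announcement already refers to Casson's work, and we do not claim the idea that flat connections should be relevant. Our starting point is Oliveira's paper \cite{Oliveira}, which raises the question again on asymptotically conical manifolds and constructs an open set of large mass monopoles when $b^2(X)=0$. The number $|H_1(Y,\mathbb{Z})|$ in theorem \ref{Main2} is the order of the group $H^1(X,\mathbb{S}^1)$ of flat twists in that construction. Virtual dimensions are studied in \cite{Kottke}, large mass limits in \cite{FO,Fadel26}, and related gluing constructions in \cite{Esfahani,WK}. As far as we know, the whole moduli space had not been determined on any asymptotically conical manifold with nontrivial fundamental group. The scattering equation is Hitchin's \cite{Hitchin}. Its use along radial lines, and the reconstruction of a monopole from Dirichlet problems for a Hermitian metric, are due to Jarvis \cite{Jarvis}, and section \ref{sec:Cone} adapts his method to the exterior of a compact set.

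\section{Preliminary Remarks}\label{sec:Prelim}

Laplacians have the sign of $\partial_x^2$, and $d\sigma$ is the area measure of $\Sigma$ normalized to have mass $1$. We put $\kappa=2\pi/\mathrm{Area}(\Sigma)$ and fix $\alpha\in(0,1)$.

\subsection{Compactness}

For any solution, the Bianchi identity gives $\nabla_A^*\nabla_A\Phi=0$. Hence $|\Phi|$ is subharmonic and
\begin{equation}\label{eq:Sub}
\tfrac12\Delta|\Phi|^2=|\nabla_A\Phi|^2=|F_A|^2 .
\end{equation}
In particular, a monopole of mass $m$ has $|\Phi|\leq m$.

\begin{lemma}\label{lem:Compact}
A solution on $X$ with $|\Phi|\leq m$ satisfies $|F_A|\leq Cm(1+m)$, with $C$ depending only on $g$. Any sequence of such solutions has a subsequence converging smoothly on compact sets, modulo gauge. For a monopole, $|F_A|\to0$ at infinity.
\end{lemma}
\begin{proof}
Integrating (\ref{eq:Sub}) against a cutoff function gives $\int_{B_s}|F_A|^2\leq Cm^2s$ on small balls. So the instanton $A-\Phi\,d\theta$ on $X\times\R$ has energy at most $Cm^2s^2$ on balls of radius $s$. Take $s$ to be a small multiple of $(1+m)^{-1}$. Uhlenbeck's small energy estimate and compactness theorem \cite[chapters 2 and 4]{DK} give the first two claims. For the last one, repeat the argument with $|\Phi|^2-m^2$ in place of $|\Phi|^2$.
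\end{proof}

\subsection{The Equation on the Cone}

Write $g_\Sigma=\nu|dz|^2$, with $z=x+iy$ and $(r,x,y)$ positively oriented. On the end, equation (\ref{eq:Bog}) is equivalent to
$$[\nabla_r-i\Phi,\nabla_x+i\nabla_y]=0,\qquad F_{xy}=r^2\nu\,\nabla_r\Phi .$$
By the first equation, transport by $\nabla_r-i\Phi$ identifies all the holomorphic bundles $E|_{\{r\}\times\Sigma}$ with $\sE$. Suppose $\sE$ is trivial, choose a holomorphic frame of determinant $1$, and transport it. Its Gram matrix $H(r,z)$ takes values in the space $\mathbb{H}$ of positive Hermitian matrices of determinant $1$. In this frame $i\Phi=\frac12H^{-1}\partial_rH$, and the second equation becomes
\begin{equation}\label{eq:HE}
\mathbf{e}(H):=\tfrac12\partial_r(H^{-1}\partial_rH)+\frac{2}{r^2\nu}\,\partial_{\bar z}(H^{-1}\partial_zH)=0 .
\end{equation}
Conversely, any solution of (\ref{eq:HE}) defines a solution of (\ref{eq:Bog}). The equation is invariant under dilations of $r$, and under the action $\gamma\cdot H=(\gamma^{-1})^*H\gamma^{-1}$ of $SL(2,\C)$.

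Let $\fs=i\,\mathfrak{su}(2)$, with $\langle u,v\rangle=\frac12\tr(uv)$. We give $\mathbb{H}$ the invariant hyperbolic metric with $d(1,e^{2u})=|u|$ for $u\in\fs$. Then
$$d(H_1,H_2)=\max_{e\neq0}\log\frac{|e|_{H_2}}{|e|_{H_1}},\qquad |\partial_rH|=|\Phi| .$$
Equation (\ref{eq:HE}) is the Hermitian Yang--Mills equation for circle invariant metrics on $X_\infty\times\mathbb{S}^1$, with the K\"ahler metric $r^{-2}(dr^2+d\theta^2)+g_\Sigma$. On invariant functions the Laplacian of this metric is $r^2\cL$, where
$$\cL=\partial_r^2+r^{-2}\Delta_\Sigma .$$
We use the following standard facts.

\begin{itemize}
\item[(H1)] If $u$ is continuous and $\cL u\geq0$ weakly, then $\max_\Sigma u(r,\cdot)$ and $\int_\Sigma u(r,\cdot)\,d\sigma$ are convex functions of $r$.
\item[(H2)] For any solution and any nonvanishing local holomorphic section $e$ of $\sE$, one has $\cL\log|e|\geq0$. For any two metrics, $\cL\,d(H_1,H_2)\geq-|\mathbf{e}(H_1)|-|\mathbf{e}(H_2)|$ weakly. (At a given point, bound $d$ from below by $\log(|e|_{H_2}/|e|_{H_1})$, where $e$ is a local holomorphic section on $X_\infty\times\mathbb{S}^1$ which realizes the maximum and has vanishing $H_1$-covariant derivative there.)
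\item[(H3)] On $[a,b]\times\Sigma$, equation (\ref{eq:HE}) has a smooth solution with any given smooth boundary values \cite[theorem 1]{Don92}. By (H2) it is unique, even among solutions which are only continuous at the boundary.
\item[(H4)] For a solution, a bound on $d(H,1)$ gives interior bounds on all derivatives of $H$ (\cite[proposition 1]{BS}, \cite[appendix C]{JW}). The difference of two such solutions satisfies a linear elliptic system, so in the interior all derivatives of $H-H'$ are bounded by multiples of $\sup d(H,H')$.
\end{itemize}

We write a variation of a solution as $\dot H=2Hu$, with $u$ traceless and $H$-self-adjoint. The linearization of (\ref{eq:HE}) is
\begin{equation}\label{eq:Jacobi}
\nabla_r^2u+r^{-2}\Delta_{A,\Sigma}u+[\Phi,[\Phi,u]]=0,
\end{equation}
and we call its solutions Jacobi fields. They satisfy
\begin{equation}\label{eq:JacobiSub}
\tfrac12\cL|u|^2=|\nabla_Au|^2+|[\Phi,u]|^2,\qquad \cL|u|\geq0 .
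\end{equation}
So the Dirichlet problem for (\ref{eq:Jacobi}) on $[1,R]\times\Sigma$ is uniquely solvable. Letting $R\to\infty$ and using (H1), there is a unique \emph{bounded} Jacobi field on $X_\infty$ with given $C^{2,\alpha}$ boundary values, and its norm is largest on the boundary. The implicit function theorem and uniqueness in (H3) also give:

\begin{itemize}
\item[(H5)] Let $H$ be a smooth solution on $[1,3]\times\Sigma$. If the boundary values of a solution $H'$ are at a sufficiently small $C^{2,\alpha}$ distance $\delta$ from those of $H$, then $\|H'-H\|_{C^{2,\alpha}}\leq C\delta$.
\end{itemize}

Finally, an eigenvalue $\lambda>0$ of $-\Delta_\Sigma$ gives solutions of $\cL u=0$ of growth $r^a$, where $a(a-1)=\lambda$. Thus $a>1$ or $a<0$, and separation of variables shows:

\begin{itemize}
\item[(H6)] Let $r_0\in\{0,1\}$. If $\cL u=0$ and $|u|\leq C(r-r_0)$ on $(r_0,\infty)\times\Sigma$, then $u$ is a constant multiple of $r-r_0$.
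\end{itemize}

\subsection{The Rational Map}

In this subsection $\sE$ need not be trivial. For $e\in\sE_z$, write $|e|_r$ for the length of its transport to radius $r$. For a holomorphic line subbundle $N\subset\sE$, define
$$\beta_N(r)=\int_\Sigma\log\frac{|e|_r}{|e|_1}\,d\sigma,\qquad e\in N_z\setminus0 .$$
We have $\partial_r\log|e|_r=\langle i\Phi e,e\rangle/|e|^2$. For local holomorphic sections of $N$, the function $-\Delta_\Sigma\log|e|_1$ is globally defined and has integral $2\pi\deg N$. With (H2), these give
\begin{equation}\label{eq:Beta}
\beta_N'\geq-\int_\Sigma|\Phi|\,d\sigma,\qquad \beta_N''\geq\frac{\kappa\deg N}{r^2}.
\end{equation}

\begin{lemma}\label{lem:Decay}
For a monopole of mass $m$ and charge $k$, there is a holomorphic line subbundle $L\subset\sE$ of degree $-k$ such that $\partial_r\log|e|_r\to-m$ uniformly for $e\in L\setminus0$. Moreover $\beta_L'\leq-m+\kappa k/r$.
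\end{lemma}
\begin{proof}
For large $r$, let $E_\pm$ be the eigenbundles of $i\Phi$. Transport acts on the graph of $y\in\mathrm{Hom}(E_-,E_+)$ by a Riccati equation
$$\nabla_ry=2|\Phi|y+\varepsilon_0+\varepsilon_2y^2 .$$
Here $|\varepsilon_j|\leq C|\nabla_A\Phi|$, which tends to $0$ by lemma \ref{lem:Compact}. So for $0<\delta\leq1$ and $R>r\geq r(\delta)$, backward transport from $R$ to $r$ maps the disc $|y|\leq\delta$ into itself, with derivative at most $e^{-m(R-r)}$.

Let $L_R\subset\sE$ be the smooth subbundle which equals $E_-$ at radius $R$. By the contraction estimate, $L_R$ converges uniformly to a subbundle $L$, and $L$ approaches $E_-$ uniformly as $r\to\infty$. This gives its degree and the rate of decay. View $L_R$ as a section of $\mathbb{P}(\sE)$. Its $\bar\partial$-derivative, measured at radius $R$ using $g_\Sigma$, is $O(R)$. Since transport is holomorphic, at a fixed radius this derivative is $O(Re^{-mR})$. Hence $L$ is holomorphic. Finally, $\beta_L'-\kappa k/r$ is nondecreasing by (\ref{eq:Beta}), and tends to $-m$.
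\end{proof}

Transport preserves the determinant, so the vectors outside $L$ grow. When the monopole is framed and $\sE$ is trivial, its rational map is $f(z)=L_z\in\mathbb{P}(\C^2)$.

A nonzero pair of sections of $\mathcal{O}(k)$ defines a rational map of degree at most $k$, after cancelling common factors. In this way $\Rat_k$ is an open subset of $\mathbb{CP}^{2k+1}$. We say that $f_n\to f$ \emph{weakly} if these maps are represented by a convergent sequence in some $\mathbb{CP}^{2k+1}$. Then $f_n\to f$ pointwise outside a finite set.

\section{Monopoles on the End}\label{sec:Cone}

We identify a rational map $f$, possibly constant, with the corresponding subbundle of $\mathcal{O}^2$.

\begin{definition}
Let $m\geq0$. A solution $H$ of (\ref{eq:HE}) on $X_\infty$ has type $(f,m)$ if
$$\max_\Sigma d(H(r,\cdot),1)\leq mr+o(r)\qquad\text{and}\qquad\beta_f(r)\leq-mr+o(r).$$
\end{definition}

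Write $H(1,\cdot)=e^{2w}$ with $w:\Sigma\to\fs$. By (H1), (H2) and (\ref{eq:Beta}), these two conditions improve to
\begin{equation}\label{eq:Type}
d(H,1)\leq m(r-1)+\max|w|,\qquad \beta_f'\leq-m+\frac{\kappa\deg f}{r}.
\end{equation}
In particular, type $(f,0)$ just means that $H$ is bounded.

\begin{proposition}\label{prop:Exterior}
For every smooth $w:\Sigma\to\fs$, every rational map $f$ and every $m\geq0$, there is a unique smooth solution $H_{w,f,m}$ of type $(f,m)$ equal to $e^{2w}$ at $r=1$. It satisfies $|\Phi|\leq m+O(1/r)$, and
\begin{equation}\label{eq:Contract}
d(H_{w,f,m},H_{w',f,m})\leq\max_\Sigma d(e^{2w},e^{2w'}).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Uniqueness.} Let $P_f(r,z)\in\mathbb{H}$ multiply standard lengths by $e^{-mr}$ on the line $f(z)$, and by $e^{mr}$ on its orthogonal complement. Let $H$ have type $(f,m)$. Put $c=\max|w|$ and $b=\log|e|_H+mr$, where $e\in f(z)$ is a standard unit vector. By (\ref{eq:Type}) we have $b\geq-c$ and
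$$e^{2d(H,P_f)}\leq\tr(P_f^{-1}H)\leq e^{2b}+e^{2c}.$$
Hence $d(H,P_f)\leq b+2c+1$, and so
\begin{equation}\label{eq:Mean}
\int_\Sigma d(H,P_f)\,d\sigma=o(r).
\end{equation}
Let $H'$ be a second solution of the same type, and $\delta$ the largest distance between the boundary values. The function $\max(d(H,H')-\delta,0)$ is a subsolution of $\cL$. Its mean is convex, nonnegative, zero at $r=1$, and $o(r)$. So it vanishes, which proves uniqueness and (\ref{eq:Contract}).

\emph{Existence.} Here the constants may depend on $w$ and $f$. Let $H_*$ be obtained from $e^{2w}$ by multiplying lengths by $e^{-m(r-1)}$ on $f(z)$, and by $e^{m(r-1)}$ on its $e^{2w}$-orthogonal complement. Then $H_*^{-1}\partial_rH_*$ is independent of $r$, and $|\partial_rH_*|=m$. As $r$ varies, the induced connections on the subbundle and on the quotient are unchanged, while the second fundamental form is multiplied by $e^{-2m(r-1)}$. So the curvature of $H_*(r,\cdot)$ on $\Sigma$ stays bounded, and $|\mathbf{e}(H_*)|\leq Cr^{-2}$.

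Let $H_R$ be the solution on $[1,R]\times\Sigma$ with the same boundary values as $H_*$. By (H2), the function $d(H_R,H_*)-C\log r$ is a subsolution, so
$$d(H_R,H_*)\leq C\Big(\log r-\frac{r-1}{R-1}\log R\Big).$$
Differentiating at the boundary, the Higgs field of $H_R$ has norm at most $m+C$ at $r=1$, and at most $m+C\frac{\log R}{R-1}$ at $r=R$. This norm is $g$-subharmonic and $1/r$ is $g$-harmonic, so it is at most $m+C\frac{\log R}{R-1}+\frac Cr$ everywhere.

By (H4), a subsequence of $H_R$ converges to a solution $H$ with $d(H,H_*)\leq C\log r$ and $|\Phi|\leq m+C/r$. The first bound shows that $H$ has type $(f,m)$ and attains its boundary values continuously. It is smooth up to the boundary by (H3), applied on $[1,3]\times\Sigma$.
\end{proof}

\begin{corollary}\label{cor:Type}
Consider a framed solution on $X$ with $\sE$ trivial, and let $m>0$. It is a monopole with mass $m$ and rational map $f$ if and only if $H$ has type $(f,m)$. If $f$ is constant, such a monopole has $F_A=0$ and $\nabla_A\Phi=0$.
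\end{corollary}
\begin{proof}
A monopole has the stated type by lemma \ref{lem:Decay} and the bound $|\partial_rH|\leq m$.

Conversely, let $H$ have type $(f,m)$ and put $k=\deg f$. Proposition \ref{prop:Exterior} and the maximum principle give $|\Phi|\leq m$ on $X$. By (\ref{eq:Beta}) and (\ref{eq:Type}), $\int_\Sigma|\Phi|\,d\sigma\geq m-\kappa k/r$. So $M(r)=\int_\Sigma|\Phi|^2d\sigma$ satisfies $0\leq m^2-M\leq2m\kappa k/r$. By (\ref{eq:Sub}), the quantity $r^2M'(r)$ is a fixed multiple of the energy inside radius $r$. It is nondecreasing, so $rM'\leq m^2-M$. Hence the energy is finite, and it is zero if $k=0$.

The Sobolev--Poincar\'e inequality on $[R,2R]\times\Sigma$ is scale invariant. It shows that the $L^6$ norm of $m-|\Phi|$ on this annulus tends to $0$ as $R\to\infty$. This function is Lipschitz by lemma \ref{lem:Compact}, so it tends to $0$ uniformly. Thus we have a monopole of mass $m$, with some rational map $f'$. By (\ref{eq:Mean}), the mean of $d(P_f,P_{f'})$ is $o(r)$. But $d(P_f,P_{f'})/r\to2m$ wherever $f\neq f'$. Hence $f=f'$.
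\end{proof}

\subsection{Dependence on the Data}

Let $W$ be the Sobolev space $L^2_{9/2}(\Sigma,\fs)$, and regard $\fs\subset W$ as the constants. For smooth $w$, define
$$T_{f,m}(w)=\tfrac12\log H_{w,f,m}(2,\cdot)\in W .$$
For $m=0$ this does not depend on $f$, and we write $T_0$. A variation $\dot w$ of the boundary values determines a bounded Jacobi field, and hence a variation of $\frac12\log H(2,\cdot)$. This defines a linear map $T'_{f,m}(w):C^{2,\alpha}\to W$, which is compact by interior regularity.

\begin{lemma}\label{lem:Dependence}
Let $w_n\to w$ in $C^{2,\alpha}$, all these functions being smooth, and let $m_n\to m$. Assume either that $f_n\to f$ weakly, or that $m=0$ and the $f_n$ are arbitrary rational maps of any degrees. Then:
\begin{enumerate}
\item $H_{w_n,f_n,m_n}\to H_{w,f,m}$ in $C^{2,\alpha}$ on compact sets, and smoothly away from $r=1$.
\item $T'_{f_n,m_n}(w_n)\to T'_{f,m}(w)$ in operator norm.
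\item $T_{f,m}(w_n)=T_{f,m}(w)+T'_{f,m}(w)(w_n-w)+o(\|w_n-w\|_{C^{2,\alpha}})$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By (H4) and (H5) it suffices to prove locally uniform convergence, and by (\ref{eq:Contract}) we may take $w_n=w$. Let $H^{b}$ be the bounded solution with these boundary values. Then (\ref{eq:Type}) and (H1) give $d(H_{w,f_n,m_n},H^b)\leq m_n(r-1)$. This settles the case $m=0$. In general it shows that every subsequence has a further subsequence converging to a solution with the right boundary values. The inequalities (\ref{eq:Type}), the second in integrated form, pass to the limit by dominated convergence. So the limit has type $(f,m)$.

2. Take a bounded sequence $\dot w_n$ in $C^{2,\alpha}$. It determines two sequences of bounded Jacobi fields, one along $H_{w_n,f_n,m_n}$ and one along $H=H_{w,f,m}$. Both are uniformly bounded. By the Schauder estimates, along a subsequence both converge in $C^2_{loc}$, and smoothly in the interior. The limits are bounded Jacobi fields along $H$ with the same boundary values, so they agree.

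3. Let $t_n=\|w_n-w\|_{C^{2,\alpha}}$. The sections $\frac1{2t_n}\log(H^{-1}H_{w_n,f,m})$ are uniformly bounded by (\ref{eq:Contract}), and bounded in $C^{2,\alpha}_{loc}$ by (H4) and (H5). Their subsequential limits are bounded Jacobi fields. Now compare them, as in item 2, with the Jacobi fields determined by $(w_n-w)/t_n$.
\end{proof}

\begin{lemma}\label{lem:Leading}
Let $m_n\to0$ be positive and let $f_n$ be arbitrary rational maps. Then a subsequence of $m_n^{-1}T_{f_n,m_n}(0)$ converges in $W$ to a constant $v\in\fs$.
\end{lemma}
\begin{proof}
By (\ref{eq:Type}), the function $\frac1{2m_n}\log H_{0,f_n,m_n}$ has norm at most $r-1$. By (H4), a subsequence converges smoothly on $r>1$ to a solution of $\cL u=0$. By (H6), the limit is $(r-1)v$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:Proof}

The proof has three steps. In subsection \ref{sub:Spaces} we describe the monopoles with a given rational map as the zeros of a Fredholm map, by matching solutions on two overlapping regions, as in Schwarz's alternating method. In subsection \ref{sub:Linear} we compute its linearization at a flat connection. In subsection \ref{sub:Nonlinear} we reduce to a finite dimensional equation and solve it, using one inequality whose proof is left to section \ref{sec:Unique}.

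\subsection{Function Spaces}\label{sub:Spaces}

Let $K=X\setminus\big((2,\infty)\times\Sigma\big)$. Let $\cS^+$ be the set of triples $c=(A,\Phi,\tau)$ modulo $L^2_5$ gauge transformations, where $(A,\Phi)$ is an $L^2_4$ solution of (\ref{eq:Bog}) on $K$, and $\tau$ is a holomorphic frame of $E|_{\partial K}$ of determinant $1$. Transporting $\tau$ inwards gives a solution $H_c$ of (\ref{eq:HE}) on $[1,2]\times\Sigma$. Put
$$w_j(c)=\tfrac12\log H_c(j,\cdot)\quad(j=1,2),\qquad \cS=\{c\in\cS^+\ |\ w_1(c)(z_0)=0\}.$$
So $\cS$ is the space of solutions on $K$ which are framed at $x_0$ and have $\sE$ trivial. It contains $\cR(Y)$, as the flat connections with $\Phi=0$.

\begin{lemma}\label{lem:Manifold}
$\cS$ is a Hilbert manifold with a smooth $SU(2)$-action. The map $w_1:\cS\to C^{2,\alpha}$ is smooth, and its values are smooth functions. The map $w_2:\cS\to W$ is smooth and Fredholm of index $0$.
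\end{lemma}
\begin{proof}
Fix a trivialization of $E$. Every map $\partial K\to SU(2)$ extends over $K$, so by polar decomposition we can choose the gauge in which $\tau=e^{w}$, with $w=w_2(c)$. Then $A|_{\partial K}$ is the unique unitary connection $B(w)$ for which $e^w$ is holomorphic. The remaining gauge transformations are trivial on $\partial K$. They act freely, with the usual slices $d_A^*a=0$. The linearized equations for $(a,\varphi,\dot w)$ are $D_c(a,\varphi)=(0,0,dB(\dot w))$, where
\begin{equation}\label{eq:D}
D_c(a,\varphi)=\big(\ast d_Aa-\nabla_A\varphi-[a,\Phi],\ d_A^*a,\ a|_{\partial K}\big)
\end{equation}
and $a|_{\partial K}$ denotes the pullback. Up to signs and compact terms, $D_c$ consists of three copies of $d+d^*$ on odd forms, with relative boundary conditions. So it is Fredholm, of index $-3\chi(K,\partial K)=3$.

We claim that the linearized system is surjective. Without boundary conditions, the first two components of $D_c$ form an operator of Dirac type on a connected manifold with nonempty boundary. It is onto by unique continuation. Since $H^1(\mathbb{CP}^1,\mathcal{O})=0$, every $\mathfrak{su}(2)$-valued $1$-form on $\partial K$ equals $dB(\dot w)+d_{B}\chi$ for some $\dot w$ and $\chi$. Extend $\chi$ over $K$ so that $d_A^*d_A\chi=0$. Adding $(d_A\chi,[\Phi,\chi])$ to $(a,\varphi)$ then corrects the third component without changing the first two. This proves the claim.

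Hence $\cS^+$ is a Hilbert manifold, and $dw_2$ has the same kernel and cokernel as $D_c$. The action of $SL(2,\C)$ on $\tau$ shows that $c\mapsto w_1(c)(z_0)$ is a submersion. So $\cS$ has codimension $3$, and $w_2|_{\cS}$ has index $0$. In our gauge, $SU(2)$ acts by conjugating $(A,\Phi,w)$, which is a smooth action. The transport equation is a linear ODE in the Banach algebra $L^2_4(\Sigma)\subset C^{2,\alpha}$, with coefficients which are $L^2$ in $r$. So $w_1$ is a smooth map. Its values are smooth because solutions are smooth in the interior of $K$, up to gauge.
\end{proof}

Now define
\begin{equation}\label{eq:Psi}
\Psi_{f,m}=w_2-T_{f,m}\circ w_1:\ \cS\to W,
\end{equation}
and write $\Psi_0$ when $m=0$. By lemma \ref{lem:Dependence}, this is a $C^1$ Fredholm map of index $0$. The map and its derivative depend continuously on $m$, and on $f$ under weak convergence. The family is $SU(2)$-equivariant. For $\gamma\in SL(2,\C)$, uniqueness in proposition \ref{prop:Exterior} gives
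\begin{equation}\label{eq:Equiv}
H_{w,\gamma f,m}=\gamma\cdot H_{w',f,m},\qquad e^{2w'}=\gamma^{-1}\cdot e^{2w}.
\end{equation}
Therefore $\Psi_{\gamma f,m}(c)$ is a $C^1$ function of $(\gamma,c)$.

\begin{proposition}\label{prop:Match}
Let $m>0$. Restriction to $K$ is a bijection from the framed monopoles of mass $m$ with rational map $f$ to the zeros of $\Psi_{f,m}$. It identifies $\tM^\circ_{k,m}$ homeomorphically with $\{(c,f)\in\cS\times\Rat_k\ |\ \Psi_{f,m}(c)=0\}$.
\end{proposition}
\begin{proof}
The equation $\Psi_{f,m}(c)=0$ says that $H_c$ and $H_{w_1(c),f,m}$ agree at $r=1$ and at $r=2$. By (H3) they then agree on $[1,2]\times\Sigma$, so they patch to a solution on $X$. The bijection now follows from corollary \ref{cor:Type}.

Suppose a sequence converges in $\tM^\circ_{k,m}$. Its holomorphic frames converge, so it converges in $\cS$. By lemma \ref{lem:Dependence} and corollary \ref{cor:Type}, every weak limit of its rational maps is the rational map of the limit. That map has degree $k$, so the convergence takes place in $\Rat_k$. Continuity of the inverse follows from lemmas \ref{lem:Compact} and \ref{lem:Dependence}.
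\end{proof}

\begin{lemma}\label{lem:Near}
Given a neighborhood of $\cR(Y)$ in $\cS$, there is $\mu>0$ such that every framed solution on $X$ with $|\Phi|\leq\mu$ has $\sE$ trivial and lies in that neighborhood.
\end{lemma}
\begin{proof}
By lemma \ref{lem:Compact}, a sequence with $\sup|\Phi|\to0$ subconverges to a flat connection with $\Phi=0$. A flat bundle on the sphere is trivial, and holomorphic triviality on $\mathbb{CP}^1$ is an open condition.
\end{proof}

\subsection{The Linear Equation}\label{sub:Linear}

Fix a nondegenerate $\rho\in\cR(Y)$, which we take to be diagonal if it is abelian. Let $\Gamma\subset SU(2)$ be its stabilizer and $\fh$ the Lie algebra of $\Gamma$. Let $\fp\subset\fs$ be the orthogonal complement of $i\fh$. Write $\Lambda$ for the derivative of $\Psi_0$ at $\rho$.

\begin{proposition}\label{prop:Linear}
The kernel of $\Lambda$ is the tangent space to the $SU(2)$-orbit of $\rho$, and $W=\mathrm{im}\,\Lambda\oplus\fp$. Moreover $i\fh\subset\mathrm{im}\,\Lambda$, and $dw_1$ vanishes on $\Lambda^{-1}(i\fh)$.
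\end{proposition}
\begin{proof}
Consider a tangent vector, with components $(a,\varphi)$, which $\Lambda$ maps to a constant $\xi\in\fs$. Let $u$ be the corresponding variation of $\frac12\log H_c$. Then $\cL u=0$ and $i\varphi=\partial_ru$. Let $u^b$ be the bounded solution of $\cL u^b=0$ on $X_\infty$ which equals $u$ at $r=1$. By hypothesis $u-u^b=\xi$ at $r=2$, so $u=u^b+(r-1)\xi$ on $[1,2]\times\Sigma$.

We can therefore extend $\varphi$ to $X$ by setting $i\varphi=\partial_ru^b+\xi$ on the end. On $K$ it is harmonic, since $\nabla_A\varphi=\ast d_Aa$ and $A$ is flat. On the end, separation of variables shows that it is harmonic, that $i\varphi\to\xi$, and that $\partial_r\varphi=o(r^{-2})$. Integration by parts gives $\nabla_A\varphi=0$. Hence $\xi\in i\fh$, and in particular $\mathrm{im}\,\Lambda\cap\fp=0$.

If $\xi=0$, then $\varphi=0$ and $d_Aa=0$. As $H^1(K,\mathrm{ad}\,\rho)=H^1(Y,\mathrm{ad}\,\rho)=0$, the form $a$ is an infinitesimal gauge transformation. So the vector only changes the framing. This identifies the kernel, which has dimension $\dim\fp$. Since the index is $0$, it follows that $W=\mathrm{im}\,\Lambda\oplus\fp$.

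Finally, for $\xi\in i\fh$, add to the flat connection the parallel Higgs field with $i\Phi=t\xi$. This gives $H_c=e^{2t(r-1)\xi}$, so $w_1=0$ and $\Psi_0=t\xi$. As $w_1$ also vanishes on the orbit of $\rho$, the last claim follows.
\end{proof}

Let $\Pi:W\to\fp$ be the projection with kernel $\mathrm{im}\,\Lambda$. It is $\Gamma$-equivariant, and on constants it is the orthogonal projection.

\subsection{The Nonlinear Equation}\label{sub:Nonlinear}

Choose a $\Gamma$-invariant slice $S$ for the $SU(2)$-action at $\rho$, and identify it equivariantly with a small ball around $0$ in a Hilbert space. By lemma \ref{lem:Dependence}, $d\Psi_{f,m}(c)\to\Lambda$ as $(c,m)\to(0,0)$, uniformly over \emph{all} rational maps $f$. Also $\Psi_{f,m}(0)=-T_{f,m}(0)=O(m)$ uniformly, by lemma \ref{lem:Leading}.

Shrink $S$ and apply the contraction mapping principle. For $m$ below a bound independent of $f$, the equation $(1-\Pi)\Psi_{f,m}(c)=0$ has a unique solution $c_f\in S$, and
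\begin{equation}\label{eq:cf}
\|c_f\|\leq C\|T_{f,m}(0)\|\leq Cm .
\end{equation}
Define the obstruction and its zero set by
$$\eta(f)=\Pi\Psi_{f,m}(c_f)\in\fp,\qquad Z_{k,m}=\{f\in\Rat_k\ |\ \eta(f)=0\}.$$
The map $\eta$ is $\Gamma$-equivariant, continuous under weak convergence, and $C^1$ along $SL(2,\C)$-orbits. For $\zeta\in\mathfrak{sl}(2,\C)$, let $\partial_\zeta$ denote the derivative along $e^{t\zeta}f$ at $t=0$. Put $\dot T=\partial_\zeta T_{f,m}(w)$, with $w=w_1(c_f)$ held fixed. Then $\|\partial_\zeta c_f\|\leq C\|\dot T\|$. Since $\Pi\Lambda=0$, we obtain
\begin{equation}\label{eq:Eta}
\eta(f)=-\Pi T_{f,m}(0)+o(m),\qquad \partial_\zeta\eta=-\Pi\dot T+o(\|\dot T\|)
\end{equation}
as $m\to0$, uniformly in $f$.

Let $\tM^\rho_{k,m}$ be the set of framed monopoles lying in the open tube $SU(2)\cdot S\subset\cS$. These are the monopoles called close to $\rho$ in theorem \ref{Main}. By (\ref{eq:cf}) and lemma \ref{lem:Near}, this set is open and closed when $m$ is small. By proposition \ref{prop:Match},
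\begin{equation}\label{eq:Tube}
\tM^\rho_{k,m}\cong SU(2)\times_\Gamma Z_{k,m}.
\end{equation}

It remains to find $Z_{k,m}$. Note that $G_\rho\cap SU(2)=\Gamma$. Write the Lie algebra of $G_\rho$ as $\fh\oplus\fq$, where $\fq=\fp$ if $\rho$ is abelian, and $\fq$ is the whole Lie algebra if $\rho$ is irreducible. In all cases, taking the Hermitian part is an isomorphism $\fq\to\fp$.

\begin{proposition}\label{prop:Positive}
For each $k\geq1$ there is $\mu>0$ with the following property. If $0<m<\mu$, $f\in Z_{k,m}$, and $\zeta\in\fq$ has Hermitian part $\xi\neq0$, then $\langle\partial_\zeta\eta,\xi\rangle>0$. If $\lambda_1(\Sigma)\geq2$, then $\mu$ is independent of $k$.
\end{proposition}

\begin{proof}[Proof of theorem \ref{Main}, assuming proposition \ref{prop:Positive}]
We claim that the action map
\begin{equation}\label{eq:Action}
G_\rho\times_\Gamma Z_{k,m}\to\Rat_k
\end{equation}
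is a homeomorphism. If $\rho$ is central, then $\fp=0$ and this is clear. Otherwise, $\gamma\mapsto\gamma^*\gamma$ identifies $\Gamma\backslash G_\rho$ with $\exp\fp\subset\mathbb{H}$, which is a hyperbolic plane or the whole space. Its tangent space at $\gamma^*\gamma$ is identified isometrically with $\fp$ by $\xi\mapsto2\gamma^*\xi\gamma$. Under this identification, the velocity of $e^{t\zeta}\gamma$ is the Hermitian part of $\zeta$. Given $f\in\Rat_k$, the function $\gamma\mapsto\eta(\gamma f)$ thus defines a $C^1$ vector field on $\exp\fp$. By proposition \ref{prop:Positive}, each of its zeros is nondegenerate and has index $+1$.

We check that this field points outwards on large spheres, locally uniformly in $f$. Write $\gamma=e^{t\xi}h$, with $h\in SU(2)$ and $\xi\in\fp$ of norm $1$. The outward unit vector at this point is $\xi$. Let $t\to\infty$ along a sequence in which $\xi$, $h$ and $f\in\Rat_k$ converge. As the limit of $f$ is not constant, $\gamma f$ converges weakly to the constant map $f_\xi$ given by the positive eigenline of $\xi$. We have $H_{0,f_\xi,m}=e^{-2m(r-1)\xi}$, so (\ref{eq:Eta}) gives $\langle\eta(f_\xi),\xi\rangle=m+o(m)$. This is positive for $m$ below a bound independent of $k$, and the continuity of $\eta$ gives the assertion.

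By the Poincar\'e--Hopf theorem, the field has exactly one zero. Locally in $f$ this zero stays in a compact set, so it depends continuously on $f$. This proves the claim. With (\ref{eq:Tube}), we get
$$\tM^\rho_{k,m}/SU(2)\cong Z_{k,m}/\Gamma\cong\Rat_k/G_\rho,$$
which is connected because $\Rat_k$ is.

The map $\fq\times\Gamma\to G_\rho$, $(\zeta,h)\mapsto e^\zeta h$, is a diffeomorphism. So (\ref{eq:Action}) also shows that $Z_{k,m}$ is a $\Gamma$-equivariant deformation retract of $\Rat_k$. Hence $\tM^\rho_{k,m}$ is homotopy equivalent to $SU(2)\times_\Gamma\Rat_k\cong(SU(2)/\Gamma)\times\Rat_k$.

Finally, the uniqueness of $c_f$ for $m=0$ shows that the class of $\rho$ is isolated. If all classes are nondegenerate, there are therefore finitely many. By lemma \ref{lem:Near}, their tubes contain all monopoles of small mass, of any charge. This proves (\ref{eq:Class}).
\end{proof}

\section{Uniqueness in an Orbit}\label{sec:Unique}

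This section proves proposition \ref{prop:Positive}. In the spirit of the Kempf--Ness theorem, we compare $\langle\partial_\zeta\eta,\xi\rangle$ with an energy, and show that this energy cannot be too small. Constants are independent of $f$, $k$ and $m$.

Let $f\in Z_{k,m}$ and $|\xi|=1$. Put $w=w_1(c_f)$, $H=H_{w,f,m}$ and $H^0=H_{0,f,m}$. Note that $H$ comes from a monopole on all of $X$. Call $\epsilon\in(0,m]$ \emph{admissible} if $d(H^0,1)\leq\epsilon(r-1)$ for $r\leq1+1/\epsilon$. By (\ref{eq:Type}), $\epsilon=m$ is admissible. For admissible $\epsilon$, it follows from (H4), (\ref{eq:cf}) and (\ref{eq:Contract}) that
\begin{equation}\label{eq:Eps}
\|T_{f,m}(0)\|+\|c_f\|+\|w\|_{C^{2,\alpha}}+\sup d(H,H^0)\leq C\epsilon .
\end{equation}

The $SL(2,\C)$ symmetry gives the Jacobi field $J=\frac12(\zeta+H^{-1}\zeta^*H)$. Let $J^b$ be the bounded Jacobi field with the same boundary values. By (\ref{eq:Equiv}), the derivative of $H$ along $e^{t\zeta}f$, with $w$ fixed, is the Jacobi field $u=J^b-J$. It vanishes at $r=1$ and is bounded by a constant at $r=1+1/\epsilon$. So (H1) and interior estimates give
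\begin{equation}\label{eq:u}
|u|\leq C\epsilon(r-1)\ \text{ for } r\leq1+1/\epsilon,\qquad \dot T=u(2,\cdot)+O(\epsilon^2)\ \text{ in } W.
\end{equation}
Define
$$q(r)=\int_\Sigma|J^b|^2d\sigma,\qquad I=\tfrac12\big(q(1)-q(2)\big).$$
By (\ref{eq:JacobiSub}), $q$ is convex. It is bounded, hence nonincreasing, and therefore
\begin{equation}\label{eq:I}
0\leq q(1)-q(r)\leq2Ir,\qquad \int_2^\infty\!\!\int_\Sigma\big(|\nabla_AJ^b|^2+|[\Phi,J^b]|^2\big)d\sigma\,dr\leq I .
\end{equation}
Expanding $|J+u|^2$ gives
\begin{equation}\label{eq:Iu}
I=-\int_\Sigma\langle\xi,\dot T\rangle\,d\sigma+O(\epsilon^2+\vartheta),\qquad \vartheta=\max_{r\leq2}\big||J|^2-1\big| .
\end{equation}
If $\rho$ is abelian, then $\zeta=\xi$ and $|J|^2$, as a function of $H$, has a critical point at $H=1$. So in this case $\vartheta=O(\epsilon^2)$. If $\rho$ is irreducible, we use instead the bound $\vartheta\leq C\|T_{f,m}(0)\|$, which follows from (\ref{eq:cf}).

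In both subsections below we argue by contradiction. We take a sequence of such data with
\begin{equation}\label{eq:Contra}
m\to0,\qquad \langle\partial_\zeta\eta,\xi\rangle\leq0,
\end{equation}
and with $\zeta$ convergent. We pass to subsequences freely and omit the index.

\subsection{Fixed Charge}

Let $k$ be fixed and take $\epsilon=m$. By lemma \ref{lem:Leading}, $T_{f,m}(0)/m$ tends to a constant $v$. Since $\eta(f)=0$, equation (\ref{eq:Eta}) gives $\Pi v=0$, so
\begin{equation}\label{eq:vxi}
\langle v,\xi\rangle=0 .
\end{equation}
If $\rho$ is irreducible, then $v=0$. So $\vartheta=o(m)$ in all cases. By (\ref{eq:u}) and (H6), $u/m$ converges on $r>1$ to $(r-1)\dot v$, for a constant $\dot v\in\fs$. By (\ref{eq:Eta}) and (\ref{eq:Iu}), both $\langle\partial_\zeta\eta,\xi\rangle/m$ and $I/m$ tend to $-\langle\xi,\dot v\rangle$. As $I\geq0$, assumption (\ref{eq:Contra}) forces $I=o(m)$.

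Now use the variable $t=mr$. By (\ref{eq:Type}) and (H4), $H$ converges to a solution $H_\infty$ on $(0,\infty)\times\Sigma$ with $d(H_\infty,1)\leq t$. The fields $J^b$ converge to a Jacobi field $J_\infty$, and by (\ref{eq:I}) the mean of $|J_\infty|^2$ is constant. By (\ref{eq:JacobiSub}), $J_\infty$ is parallel and commutes with the Higgs field. In the holomorphic frame it is thus independent of $t$ and holomorphic in $z$, hence constant. Letting $t\to0$ in (\ref{eq:u}) shows that $J_\infty=\xi$.

So $\xi$ is $H_\infty$-self-adjoint, which means that $H_\infty=e^{2\psi\xi}$ for a real function $\psi$. Then $\cL\psi=0$ and $|\psi|\leq t$, so $\psi=at$ by (H6), with $|a|\leq1$. Integrating the second inequality in (\ref{eq:Type}) from $1/m$ to $t/m$ and passing to the limit, we find
$$|a|(t-1)\geq t-1-\kappa k\log t\qquad\text{for all } t>1 .$$
Hence $|a|=1$.

Let $e$ be the unit eigenvector of $\xi$ with $\log|e|_{H_\infty}=-t$. The function $\int_\Sigma\log|e|_{H^0}\,d\sigma$ is convex in $r$ and vanishes at $r=1$. At $r=1/m$ it tends to $-1$, by (\ref{eq:Eps}). So at $r=2$ it is at most $-m+o(m)$. On the other hand, its value there is $m\langle ve,e\rangle+o(m)$, and $\langle ve,e\rangle=\pm\langle v,\xi\rangle$. This contradicts (\ref{eq:vxi}), and proves the first part of proposition \ref{prop:Positive}.

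\subsection{All Charges at Once}

Assume now that $\lambda_1(\Sigma)\geq2$, and allow $k$ to vary. The function $\max_\Sigma d(H^0,1)$ is convex, unbounded, and zero at $r=1$. We can therefore define an admissible $\epsilon$ by
\begin{equation}\label{eq:Scale}
\max_\Sigma d\big(H^0(1+1/\epsilon,\cdot),1\big)=1 .
\end{equation}
This may be much smaller than $m$, so we need sharper error terms.

\begin{lemma}\label{lem:Sharp}
There is a constant $c_0>0$ such that, for small $m$,
$$\langle\partial_\zeta\eta,\xi\rangle=I+O(\epsilon^2),\qquad |\langle i\Phi,J^b\rangle|\leq C\epsilon^2r\ \text{ for } r\leq c_0/\epsilon .$$
\end{lemma}
\begin{proof}
All estimates are on $1\leq r\leq c_0/\epsilon$, where $c_0$ is decreased finitely many times, and gradients are measured with $g$. In the first two steps $w'$ is any smooth function with $\|w'\|_{C^{2,\alpha}}\leq C\epsilon$, and we write $H_{w',f,m}=e^{2U}$. Equation (\ref{eq:HE}) takes the form
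\begin{equation}\label{eq:Q}
\cL U=Q(U,\nabla U),
\end{equation}
where $Q$ is smooth, and quadratic in $\nabla U$. Moreover $Q(0,\nabla U)$ is a multiple of $r^{-2}\nu^{-1}[\partial_{\bar z}U,\partial_zU]$, so it involves only derivatives tangent to $\Sigma$. We have $|U|\leq C\epsilon r$. Then (H4), dilation invariance and (H5) give $|\nabla U|\leq C\epsilon$. When $w'=w$, the derivative $\dot U=\partial_\zeta U$ solves the linearization of (\ref{eq:Q}), vanishes at $r=1$, and obeys the same two bounds, by (\ref{eq:u}).

\emph{Step 1: $\|T'_{f,m}(w')-T_0'(0)\|\leq C\epsilon$.} Take boundary data of $C^{2,\alpha}$ norm $1$. Let $V$ be the variation of $U$ given by the bounded Jacobi field with these data, and let $V_0$ be the bounded solution of $\cL V_0=0$ with the same data. Since $\lambda_1\geq2$, we have $|\nabla V_0|\leq Cr^{-2}$. So $V-V_0$ solves the linearization of (\ref{eq:Q}) up to an error $O(\epsilon r^{-2}+\epsilon^2)$. Its length $y$ in the metric of $\mathbb{H}$ then satisfies $\cL y\geq-C(\epsilon r^{-2}+\epsilon^2)$. Also $y=0$ at $r=1$, and $y\leq C$ at $r=c_0/\epsilon$. Applying (H1) to $y-C\epsilon\log r+C\epsilon^2(r-1)^2$ gives $y\leq C\epsilon r$. Interior estimates near $r=2$ finish this step.

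It follows that $d\Psi_{f,m}(c)=\Lambda+O(\epsilon)$ for $\|c\|\leq C\epsilon$. As $\Psi_{f,m}(c_f)=0$, we get
\begin{equation}\label{eq:Second}
\Lambda c_f=T_{f,m}(0)+O(\epsilon^2),\qquad \partial_\zeta\eta=-\Pi\dot T+O(\epsilon^2).
\end{equation}

\emph{Step 2.} Suppose that $\|w'\|_{C^{2,\alpha}}\leq C\epsilon^2$. Let $V$ be $U$, or either of $U,\dot U$ when $w'=w$. We claim that there is a constant $v\in\fs$ such that
\begin{equation}\label{eq:Radial}
\partial_rV=v+O(\epsilon^2r),\qquad V(2,\cdot)=v+O(\epsilon^2)\ \text{ in } W .
\end{equation}
By (\ref{eq:Q}), $|\cL V|\leq C\epsilon^2$, and near $r=2$ the same bound holds for all derivatives of $\cL V$. So the mean $\bar V(r)$ of $V$ over $\Sigma$ has $\bar V''=O(\epsilon^2)$, and it satisfies (\ref{eq:Radial}). Since $\lambda_1\geq2$, the function $y(r)=\|V-\bar V\|_{L^2(\Sigma)}$ satisfies
$$y''-2r^{-2}y\geq-\|\cL V\|_{L^2(\Sigma)}$$
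weakly. Moreover $y(1)\leq C\epsilon^2$ and $y(c_0/\epsilon)\leq C$. A multiple of $(\epsilon r)^{3/2}$ is a barrier, so local elliptic estimates give $|\nabla(V-\bar V)|\leq C\epsilon(\epsilon r)^{1/2}$. By the structure of $Q$, this improves the bound on $|\cL V|$ to $C\epsilon^3r$. Now a multiple of $2(\epsilon r)^2-(\epsilon r)^3$ is a barrier. Thus $y\leq C\epsilon^2r^2$, and elliptic estimates give (\ref{eq:Radial}).

\emph{Step 3.} Step 2 with $w'=0$ shows that $T_{f,m}(0)=v+O(\epsilon^2)$ for a constant $v$. By (\ref{eq:Second}), $\Pi v=O(\epsilon^2)$, and $c_f$ is within $O(\epsilon^2)$ of $\Lambda^{-1}(i\fh)$. Proposition \ref{prop:Linear} then gives $\|w\|_{C^{2,\alpha}}\leq C\epsilon^2$. If $\rho$ is irreducible we also get $T_{f,m}(0)=O(\epsilon^2)$, so $\vartheta=O(\epsilon^2)$ in all cases.

Step 2 now applies with $w'=w$. It shows that $\dot T=\dot U(2,\cdot)$ is constant up to $O(\epsilon^2)$. So the first claim of the lemma follows from (\ref{eq:Iu}) and (\ref{eq:Second}). It also shows that $i\Phi=\partial_rU+O(\epsilon^2r)=v+O(\epsilon^2r)$, with the same $v$ as above, by (\ref{eq:Contract}). The second claim follows, because $J^b=\xi+O(\epsilon r)$, $v=O(\epsilon)$ and $\langle v,\xi\rangle=O(\epsilon^2)$.
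\end{proof}

\begin{proof}[End of the proof of proposition \ref{prop:Positive}]
By (\ref{eq:Contra}) and lemma \ref{lem:Sharp}, we have $I\leq C\epsilon^2$. Define
$$B=\max_{r\geq1/\epsilon}\ r^{-1}\max_\Sigma|\Phi(r,\cdot)|,$$
and let $R\geq1/\epsilon$ be a radius where the maximum is attained. Then $BR\leq m$. By the maximum principle on $X$, the function $\max_\Sigma|\Phi(r,\cdot)|$ is nondecreasing. Since $|\Phi|=|\partial_rH|$, equations (\ref{eq:Scale}) and (\ref{eq:Eps}) show that it is at least $\epsilon/2$ at $r=1+1/\epsilon$. Hence
\begin{equation}\label{eq:B}
B\geq\epsilon^2/4,\qquad I\leq CB,\qquad IR\leq Cm\to0 .
\end{equation}
We shall show that $|\Phi|=o(BR)$ at radius $R$, which is absurd.

Put $\psi=\langle i\Phi,J^b\rangle$ and $\omega=\langle i\Phi,\nabla_AJ^b\rangle$. By lemma \ref{lem:Sharp} and (\ref{eq:B}), $|\psi|\leq CBr$ on all of $X_\infty$. Since $\Phi$ is harmonic and $J^b$ solves (\ref{eq:Jacobi}), a direct computation gives
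\begin{equation}\label{eq:psi}
\Delta_g\psi=2\,\mathrm{div}\,\omega-\frac2r\,\omega(\partial_r).
\end{equation}
We have $|\Phi|\leq\min\{m,B\max(r,R)\}$. So for fixed $\delta\in(0,1)$, the Cauchy--Schwarz inequality and (\ref{eq:I}) give
\begin{equation}\label{eq:omega}
\int_{\delta R}^\infty\!\int_\Sigma|\omega|\,d\sigma\,\frac{dr}r\leq I^{1/2}\Big(\int_{\delta R}^\infty\max_\Sigma|\Phi|^2\,\frac{dr}{r^2}\Big)^{1/2}\leq C_\delta(IBm)^{1/2}=o(B).
\end{equation}

Use the variable $t=r/R$ and put $\hat\psi=\psi/(BR)$. It satisfies (\ref{eq:psi}) on the rescaled cone, with $\omega$ replaced by a form of length $|\omega|/B$. This form tends to $0$ in $L^2_{loc}$, because $IR\to0$. By Caccioppoli's inequality and Rellich's theorem, $\hat\psi$ converges in $L^2_{loc}$ to a harmonic function on $(0,\infty)\times\Sigma$ which is bounded by $Ct$. Such a function has the form $t\,h$, where $-\Delta_\Sigma h=2h$.

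We claim that $h=0$. Let $\chi(t)$ vanish for $t\leq1$ and equal $1$ for $t\geq2$. Test the equation for $\hat\psi$ against $\chi t^{-2}h$, which is harmonic for $t\geq2$. Each $\hat\psi$ in the sequence is a bounded function, so there is no contribution from infinity. By (\ref{eq:omega}), the right hand side contributes $o(1)$. In the limit, Green's formula gives
$$0=\int t\,h\,\Delta(\chi t^{-2}h)=-3\,\mathrm{Area}(\Sigma)\int_\Sigma h^2d\sigma .$$
So $\hat\psi\to0$ in $L^2_{loc}$.

Finally, consider the identity $|\Phi|^2|J^b|^2=\psi^2+\frac14|[\Phi,J^b]|^2$ on $\frac12\leq t\leq2$. By (\ref{eq:I}) and (\ref{eq:B}), the mean of $|[\Phi,J^b]|^2/(BR)^2$ on this annulus is at most $CI/(B^2R^3)\leq C\epsilon$. Also $|J^b|\leq1+o(1)$, while $q(r)\geq q(1)-4IR\to1$ there. So $|J^b|\to1$ in measure. It follows that the bounded functions $|\Phi|/(BR)$ tend to $0$ in $L^1$ on the annulus. They are subharmonic, so they tend to $0$ uniformly at $t=1$. This is the desired contradiction.
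\end{proof}

\section{Monopoles of Arbitrary Mass}\label{sec:Degree}

\subsection{Properness}

The next result, together with proposition \ref{prop:Match}, proves the first assertion of theorem \ref{Main2}.

\begin{proposition}\label{prop:Proper}
Consider a sequence of monopoles in $\tM^\circ_{k,m_n}$, with $m_n\to m>0$, whose rational maps $f_n$ converge to $f$ in $\Rat_k$. Then a subsequence converges to an element of $\tM^\circ_{k,m}$ with rational map $f$.
\end{proposition}
\begin{proof}
By lemma \ref{lem:Compact}, we may assume convergence to a solution with $|\Phi|\leq m$, whose holomorphic bundle we call $\sE$. Let $\tau_n:\mathcal{O}^2\to\sE_n$ be the holomorphic frames, which are unitary at $z_0$, and put $\ell_n=\max_\Sigma|\tau_n|$. If $\ell_n$ is bounded, the frames subconverge to a holomorphic frame of $\sE$. The result then follows from lemma \ref{lem:Dependence} and corollary \ref{cor:Type}.

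Suppose instead that $\ell_n\to\infty$. Then $\tau_n/\ell_n$ subconverges to a nonzero holomorphic map $\tau:\mathcal{O}^2\to\sE$ with $\det\tau=0$ and $\tau(z_0)=0$. Its image lies in a line subbundle $N$ with $\deg N\geq1$.

Represent $f_n$ and $f$ by nowhere vanishing maps $s_n\to s$ from $\mathcal{O}(-k)$ to $\mathcal{O}^2$. After normalizing their sup norms to be $1$, the maps $\tau_ns_n$ subconverge to a nonzero map $\mathcal{O}(-k)\to\sE$. Its image lies in a line subbundle $L$ with $\deg L\geq-k$. Passing to the limit in lemma \ref{lem:Decay} gives $\beta_L(r)\leq-m(r-1)+\kappa k\log r$. On the other hand, (\ref{eq:Beta}) gives $\beta_N'\geq-m+\kappa(1-1/r)$. Hence $N\neq L$. The map $N\to\sE/L\cong L^{-1}$ is therefore nonzero, and $\deg N\leq k$.

Now $\tau s$ takes values in both $N$ and $L$, so it vanishes. Thus $\tau$ induces a nonzero map from $\mathcal{O}^2/\mathrm{im}\,s\cong\mathcal{O}(k)$ to $N$, which vanishes at $z_0$. So $\deg N\geq k+1$, a contradiction.
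\end{proof}

\subsection{Orientations}

From now on $b^1(Y)=0$. For a Euclidean vector bundle $V\to K$ with an orthogonal connection, let $D_V$ be the operator (\ref{eq:D}) with coefficients in $V$ and $\Phi=0$. The space of connections is affine, so the two orientations of its determinant line do not depend on the connection. For the product bundle, $D_{\R^n}$ is onto and has kernel $\R^n$, which gives a standard orientation.

The manifold $K$ retracts onto a $2$-complex, and $Spin(n)$ is $2$-connected for $n\geq3$. So a spin bundle $V$ of rank at least $3$ has a trivialization compatible with its spin structure, unique up to homotopy. This gives $D_V$ a \emph{spin orientation}, which is compatible with direct sums.

Apply this to $\mathfrak{su}(E)$. By the proof of lemma \ref{lem:Manifold}, we obtain an orientation of the determinant line of $dw_2$ on $\cS^+$. Since $\cS$ has normal bundle $\fs$, we also obtain one on $\cS$. The derivative of $\Psi_{f,m}$ differs from $dw_2$ by a compact operator, so all the maps $\Psi_{f,m}$ are coherently oriented.

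If $V$ is the sum of a product bundle and a complex bundle, $D_V$ also has a \emph{split orientation}: the standard one on the first summand and the complex one on the second. We compare the two by stabilizing, as Donaldson does for instantons \cite{Don87}.

\begin{lemma}\label{lem:Orient}
For a flat Hermitian line bundle $L\to K$, the ratio of the spin and split orientations of $\mathfrak{su}(L\oplus L^{-1})=\R\oplus L^2$ does not depend on $L$.
\end{lemma}
\begin{proof}
Consider a bundle $V$ associated with $L$ by a real representation of $U(1)$, written as a trivial summand plus a complex one, which lifts to the spin group. The lift is unique, and makes $V$ spin. Let $\varepsilon(V)=\pm1$ be the ratio of the two orientations, divided by its value when $L$ is trivial.

This sign is multiplicative under direct sums. It is unchanged if a summand $L^j$ is replaced by its conjugate $L^{-j}$. Indeed, this changes both orientations by signs independent of $L$, because $D_{L^j}$ has complex index $1$ for every $L$. Finally, $\varepsilon(V)=1$ if the complex summand has structure group $SU(n)$, for then the spin trivialization can be taken to be complex linear on it. Hence
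$$\varepsilon(\R\oplus L^2)=\varepsilon(\R\oplus L^2\oplus L\oplus L^{-1})=\varepsilon(\R\oplus L^2\oplus L^{-1}\oplus L^{-1})=1 .$$
\end{proof}

\subsection{The Degree}

We use the degree of an oriented $C^1$ Fredholm map of index $0$ with compact zero set \cite{ET,BF}. It is the signed count of zeros when these are all regular, and in particular it vanishes when there are none. It is constant in oriented one-parameter families for which the maps and their derivatives vary continuously and the total zero set is compact.

\begin{lemma}\label{lem:Constant}
Let $m>0$ and let $f_0$ be the constant map $[1:0]$. Then $\Psi_{f_0,m}$ has exactly $|H_1(Y,\mathbb{Z})|$ zeros. They are regular, and they all have the same sign.
\end{lemma}
\begin{proof}
By corollary \ref{cor:Type} and proposition \ref{prop:Match}, the zeros are the flat bundles $L\oplus L^{-1}$ with $i\Phi=\mathrm{diag}(-m,m)$ and a diagonal framing. Any two such framings are equivalent. So there is one zero for each homomorphism $H_1(Y,\mathbb{Z})\to U(1)$.

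Each zero is fixed by the diagonal circle in $SU(2)$. Hence $d\Psi_{f_0,m}$, and all the operators used to orient it, split into a diagonal part and an off-diagonal part. The first does not depend on $L$, and the second is complex linear. Once the zeros are known to be regular, it follows that their signs with respect to the split orientations all agree. By lemma \ref{lem:Orient}, so do their actual signs.

A vector in the kernel of $d\Psi_{f_0,m}$ consists of a solution $(a,\varphi)$ of the linearized equation on $K$, and a bounded Jacobi field $u$ on $X_\infty$. On the overlap they define the same deformation, up to gauge. On the diagonal part, the proof of proposition \ref{prop:Linear} applies with trivial coefficients. As $b^1(Y)=0$, it shows that this part of $(a,\varphi)$ is an infinitesimal gauge transformation.

On the off-diagonal part we have $\cL|u|\geq4m^2|u|$, so $u$ and its derivatives decay exponentially. The form $a'=a-d_A(\mathrm{ad}_\Phi^{-1}\varphi)$ is unchanged by infinitesimal gauge transformations. So it is defined on all of $X$, decays exponentially, and satisfies $\ast d_Aa'=-[\Phi,a']$. The operator $\ast d_A$ is symmetric and commutes with the skew operator $\mathrm{ad}_\Phi$. Pairing the equation with $[\Phi,a']$ therefore gives $a'=0$.

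Thus the vector only changes the framing, by some $\zeta\in\mathfrak{su}(2)$. This does not change $H(1,\cdot)=1$, so $u=0$. Then it does not change $H(2,\cdot)=\mathrm{diag}(e^{-2m},e^{2m})$ either. So $\zeta$ is diagonal, and the vector is zero. As the index is $0$, the zeros are regular.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{Main2}]
Fix $f\in\Rat_k$ and $m>0$. By lemma \ref{lem:Near}, there is $m_1\in(0,m]$ such that every solution on $X$ with $|\Phi|\leq m_1$ has $\sE$ trivial. First decrease the mass from $m$ to $m_1$, keeping $f$ fixed. The total zero set of this family is compact by proposition \ref{prop:Proper}.

Then keep the mass $m_1$, and move $f$ along a path in $\mathbb{CP}^{2k+1}$ to a point representing $f_0$. Every zero in this second family is a solution on $X$ with $|\Phi|\leq m_1$. By lemma \ref{lem:Compact} and the choice of $m_1$, any sequence of them subconverges in $\cS$. So this total zero set is also compact.

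Lemma \ref{lem:Dependence} provides the continuity needed in both families. By lemma \ref{lem:Constant},
$$\deg\Psi_{f,m}=\deg\Psi_{f_0,m_1}=\pm|H_1(Y,\mathbb{Z})|\neq0 .$$
Hence $\Psi_{f,m}$ has a zero, which by proposition \ref{prop:Match} is a monopole of mass $m$ with rational map $f$.
\end{proof}

\end{document}
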